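\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amssymb,theorem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
{\theorembodyfont{\normalfont}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}}

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\proof}[1][Proof.]{\smallskip\noindent{\em #1}}
\def\endproof{\hfill\ensuremath{\square}\par\medskip}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Lk}{{\mathcal L}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Map}{\operatorname{Map}}
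\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\renewcommand{\phi}{\varphi}

\title{The Segal conjecture for higher groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction.}

Apart from ordinary continuous maps, the most basic source of stable
maps is the transfer. A {\em span} from a space $Y$ to a space $X$
is a diagram $Y \gets Y' \to X$ in which $Y' \to Y$ is a finite
covering, and every span gives a map of suspension spectra. The
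Segal conjecture asserts that if $Y=BG$ for a finite group $G$ and
$X$ is a point, then up to completion, spans account for all stable
maps. It was proved by Lin \cite{lin} and Gunawardena \cite{gun} for
groups of prime order, by Adams, Gunawardena and Miller \cite{agm}
for elementary abelian groups, and by Carlsson \cite{car} in
general. Later it was extended to the case when $X$ is the
classifying space of a finite or a compact Lie group \cite{lmm},
\cite{msz}.

Spans are also the material from which Kaledin \cite{ka} builds
derived Mackey functors. His construction makes sense for any
category with fibered products. For finite $G$-sets, he shows that
the result is glued from categories of representations by a
generalized Tate cohomology, and he closes by asking what happens
when complexes are replaced by spectra. The formal side of this
question has been settled in \cite{ba}, \cite{gl}, \cite{amr}. The
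gluing becomes a functor $\Phi^{BG}$ on spectra with a $G$-action,
and Carlsson's theorem computes its value on finite
$G$-complexes. It is then natural to ask what this functor does to
other spaces, and whether spans still describe stable maps when the
source is not the classifying space of a group.

\medskip

In this paper we answer both questions. Fix a prime $p$, and write
$\Sph[X]$ for the $p$-completion of $\Sigma^\infty_+X$. A space is
{\em $p$-finite} if it has finitely many components and finitely
many non-trivial homotopy groups, all of them finite $p$-groups. The
connected ones are the classifying spaces of ``higher $p$-groups''.
Our main result, Theorem~\ref{main}, says that for any connected
$p$-finite $Y$ and any $p$-finite $X$, spans induce an equivalence
$$
\bigoplus_{(H)}\Sph\bigl[\Map(Y_H,X)_{hW_H}\bigr] \cong
F(\Sph[Y],\Sph[X]).
$$
Here $F$ is the function spectrum, $H$ runs over the conjugacy
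classes of subgroups of $\pi_1Y$, $Y_H \to Y$ is the corresponding
covering, and $W_H$ is its group of deck transformations. The
theorem allows $X$ to vary over $Y$, and it allows the groups
$\pi_nY$, $n \geq 3$, to be infinite. By passing to a limit, it
covers every connected target $X$ whose mod $p$ homology is of
finite type. It has the following consequences.
\begin{enumerate}
\item After group completion and $p$-completion, the category of
  spans between $p$-finite spaces is a full subcategory of the
  category of spectra. In particular, if $Y$ is simply connected,
  then stabilization commutes with taking maps out of $Y$:
  $F(\Sph[Y],\Sph[X]) \cong \Sph[\Map(Y,X)]$
  (Corollary~\ref{spans}).
\item For a finite $p$-group $G$ acting on a $p$-finite space $X$,
  the gluing functor computes homotopy fixed points:
  $\Phi^{BG}\Sph[X] \cong \Sph[X^{hG}]$ (Proposition~\ref{tate}).
\item A connected $p$-finite space is determined among such spaces
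  by its suspension spectrum. The same is true, after
  $p$-completion, for simply connected spaces of finite type with
  finitely many non-trivial homotopy groups (Theorem~\ref{rigid}).
\item H.~Miller's conjectural characterization of the classifying
  spaces of $p$-local finite groups holds: they are exactly the
  spaces that receive a finite map from some $BS$, $S$ a finite
  $p$-group, together with a stable transfer satisfying Frobenius
  reciprocity (Theorem~\ref{miller}).
\end{enumerate}

As far as we know, the formula is new as soon as $Y$ has higher
homotopy groups, except for the vanishing of the reduced stable
cohomotopy of Eilenberg--Mac Lane spaces, which is due to Lee
\cite{lee}. For $Y=BG$ with $G$ elementary abelian, the link between
stable maps and unstable mapping spaces goes back to Lannes and
Zarati \cite{lz} and to Lannes \cite{la}, and we make no claim to
that case. For classifying spaces of $p$-groups, (iii) is a theorem
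of Nishida \cite{ni}. In (iv), the fact that $p$-local finite groups
have such transfers is due to Ragnarsson \cite{r1}, \cite{r2}, who
also proved the converse for elementary abelian $S$. The general
converse was the open part. Substantial progress on it was made by
Ragnarsson and Stancu \cite{rs}, and the idea that one should use a
form of the Segal conjecture with target $X$ comes from these
papers.

The only case of the Segal conjecture that we use is that of the
group of order $p$, in the form given by Lun{\o}e-Nielsen and Rognes
\cite{lr} and by Nikolaus and Scholze \cite{ns}. The point is that
the statement with arbitrary $p$-finite coefficients is stable under
extensions of $Y$, so that it can be proved one Eilenberg--Mac Lane
space at a time. (For cyclic groups, there is a related induction in
\cite{bblr}.) The passage to arbitrary coefficients uses
cosimplicial resolutions and the convergence properties of
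$p$-finite spaces, in the manner of Bousfield \cite{bo}, Lannes
\cite{la}, Morel \cite{mo} and Lurie \cite{lu}.

We should say what is not done. We work at one prime, and we do not
treat sources whose fundamental group is not a $p$-group. If
$\pi_2Y$ is infinite, the formula is false, and for simply connected
$Y$ we prove that it remains true on $\pi_0$.

\medskip

Section~\ref{pre.sec} collects the facts about limits of $p$-finite
spaces that we need. In Section~\ref{span.sec} we construct the
comparison map and establish its formal properties, and in
Section~\ref{main.sec} we prove the main theorem. Statements
(i)--(iii) are deduced in Section~\ref{stable.sec}, and
Section~\ref{fusion.sec} is devoted to Miller's conjecture.

\section{Homotopical preliminaries.}\label{pre.sec}

\subsection{Generalities.}
We work in the $\infty$-categories of spaces and spectra, so all
limits and colimits are homotopy limits and colimits. Homology,
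cohomology and cochains have coefficients in $\Fp$ unless stated
otherwise. We write $\wh{E}$ for the $p$-completion of a spectrum
$E$, $[Y,X]$ for $\pi_0\Map(Y,X)$, and $\Z_p\br{A}$ for the free
$\Z_p$-module on a set $A$.

A space is {\em of finite type} if it has a CW model with finite
skeleta. We use the following standard facts without comment. A
$p$-finite space is of finite type, and $p$-finite spaces are closed
under finite limits. A connected $p$-finite space is obtained from a
point by finitely many principal fibrations with fibers $K(\Z/p,n)$,
$n \geq 1$. Homology commutes with limits of towers of connective
spectra, up to the usual $\lim^1$ term, and so does a colimit over a
category with finitely many morphisms.

A {\em family} of spaces or spectra over a space $Y$ is a functor
$X$ out of $Y$, and $\Gamma(Y,X)$ is its limit, the space or
spectrum of sections. Pullbacks of a family are denoted by the same
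letter. For a constant family, $\Gamma(Y,X)=\Map(Y,X)$. For $Y=BG$,
a family is an object with a $G$-action, and
$\Gamma(Y,X)=X^{hG}$. A family of spaces is {\em $p$-finite} if its
values are. If the values are $d$-truncated, then $\Gamma(Y,X)$ is
$d$-truncated and only depends on the $(d+1)$-skeleton of $Y$. Thus
if $Y$ is of finite type and $X$ is $p$-finite, then $\Gamma(Y,X)$
is $p$-finite.

\begin{lemma}\label{acyclic}
Let $Y' \to Y$ be a map whose fibers are connected and have trivial
reduced homology. Then $\Gamma(Y,X) \cong \Gamma(Y',X)$ for every
family $X$ of $p$-finite spaces or of $p$-complete spectra over $Y$.
\end{lemma}

\proof{} It suffices to check that $X_y \to \Map(Y'_y,X_y)$ is an
equivalence for every $y \in Y$. For spectra, this is the definition
of $p$-completeness. For spaces, it holds for $K(\Z/p,n)$, and the
general case follows by induction on the Postnikov tower.
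\endproof

\subsection{Towers.}
Let $Z$ be a space whose homology is finite-dimensional in each
degree. An {\em approximation} of $Z$ is a map from $Z$ to a tower
$\{Z_i\}$ of $p$-finite spaces such that
$\colim H^*(Z_i) \cong H^*(Z)$. If $Z$ is connected, it has an
approximation by connected spaces whose limit is the Bousfield--Kan
completion $\wh{Z}$: one takes the Postnikov truncations of the
Bousfield--Kan tower \cite[Ch.~III]{bk}. If the homotopy groups of
$Z$ are finite $p$-groups, one can take the Postnikov tower of $Z$.

\begin{lemma}\label{tower}
\begin{enumerate}
\item For any approximation, $\Sph[Z] \cong \lim\Sph[Z_i]$.
\item For an approximation in which $Z$ and the $Z_i$ are connected,
  we have $\colim\Map(Z_i,K) \cong \Map(Z,K)$ for every $p$-finite
  $K$. If $Z$ itself is $p$-finite, then $Z \cong \lim Z_i$.
\item If the limit $Z$ of a tower $\{Z_i\}$ of $p$-finite spaces is
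  $p$-finite, then the tower is an approximation of $Z$.
\end{enumerate}
\end{lemma}

\proof{} The map in (i) is a homology isomorphism of $p$-complete
spectra that are bounded below. In (ii), we may assume that $K$ is
connected. The claim holds for $K=K(\Z/p,n)$, and both sides commute
with finite limits in $K$, so it holds in general. If $Z$ is
$p$-finite, it follows that $Z$ and $\{Z_i\}$ are isomorphic as
pro-objects, and so have the same limit.

In (iii), all the homotopy groups are finite, so there are no
$\lim^1$ terms and $\pi_jZ=\lim\pi_jZ_i$ for all $j \geq 0$ and all
base points. A tower of finite sets with a finite limit is
pro-isomorphic to that limit. Therefore $Z \to \{Z_i\}$ is a
pro-isomorphism on homotopy, hence on homology \cite[III.3]{bk}.
\endproof

\subsection{Totalizations.}
Suspension spectra do not usually commute with limits of
cosimplicial spaces. For $p$-finite spaces they do, and this can be
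checked in homology.

\begin{lemma}\label{crit}
Let $E \to E^\bullet$ be a coaugmented cosimplicial object in
connective spectra. If
$H\Fp \wedge E \to \Tot(H\Fp \wedge E^\bullet)$ is an equivalence,
then so is $\wh{E} \to \Tot\wh{E}^\bullet$.
\end{lemma}

\proof{} The spectra $M$ for which
$M \wedge E \cong \Tot(M \wedge E^\bullet)$ form a thick
subcategory. It contains $H\Fp$, hence every Postnikov truncation
$M_k$ of the mod $p$ Moore spectrum. For a connective spectrum $E'$,
we have $E'/p \cong \lim_k M_k \wedge E'$. Since limits commute with
each other, $E/p \cong \Tot(E^\bullet/p)$.
\endproof

\begin{lemma}\label{tot}
Let $Z^\bullet$ be a cosimplicial space whose terms are $p$-finite
and $d$-truncated for a fixed $d$. Then $\Tot Z^\bullet$ is
$p$-finite, and $\Sph[\Tot Z^\bullet] \cong \Tot\Sph[Z^\bullet]$.
\end{lemma}

\proof{} A finite $p$-group acts nilpotently on every
finite-dimensional $\Fp$-vector space. Thus by Dwyer's convergence
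theorem for the Eilenberg--Moore spectral sequence \cite{dw}, the
cochain functor $C^*$ sends fibered products of $p$-finite spaces to
pushouts of $E_\infty$-algebras over $\Fp$. It also sends the point
to $\Fp$, so it sends all finite limits to finite colimits.

The partial totalization $\Tot_nZ^\bullet$ is a finite limit of the
spaces $Z^m$, indexed by the non-empty subsets of $\{0,\dots,n\}$,
and it coincides with $\Tot Z^\bullet$ for $n>d+1$. In particular
$\Tot Z^\bullet$ is $p$-finite. Taking the colimit over $n$, we see
that $C^*(\Tot Z^\bullet)$ is the geometric realization of the
simplicial $E_\infty$-algebra $C^*(Z^\bullet)$. Geometric
realizations of $E_\infty$-algebras are computed on the underlying
complexes. All our spaces are of finite type, so after dualizing we
get $C_*(\Tot Z^\bullet) \cong \Tot C_*(Z^\bullet)$. Now apply
Lemma~\ref{crit}.
\endproof

\subsection{Graded cosimplicial vector spaces.}
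Let $K^\bullet$ be a cosimplicial finite pointed set, with base
point $o$. A cosimplicial $\Fp$-vector space $M^\bullet$ is {\em
graded by $K^\bullet$} if we are given decompositions
$M^m=\bigoplus_{k \in K^m}M^m_k$ such that each structure map
$\theta$ sends $M_k$ into $M_{\theta(k)}$.

\begin{lemma}\label{boole}
If $K^0=\{o\}$ and $M^m_o=0$ for all $m$, then the cochain complex
of $M^\bullet$ is acyclic.
\end{lemma}

\proof{} Let $R_m$ be the ring of $\Fp$-valued functions on $K^m$,
and let $I_m \subset R_m$ be the ideal of functions vanishing at
$o$. The dual $N_\bullet$ of $M^\bullet$ is a simplicial module over
the simplicial ring $R_\bullet$. The ideal $I_m$ is a direct summand
of $R_m$, and $I_m \otimes_{R_m}N_m=N_m$ because $M^m_o=0$. Hence
$N_\bullet$ is equivalent to the realization of the bar construction
whose terms are the simplicial vector spaces
$I_\bullet \otimes R_\bullet^{\otimes j} \otimes N_\bullet$,
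$j \geq 0$, with tensor products over $\Fp$.

Since $I_0=0$, we have $\pi_0I_\bullet=0$. Assume that
$\pi_iN_\bullet=0$ for $i<c$. By the K\"unneth formula, all the
terms of the bar construction then have $\pi_i=0$ for $i \leq c$,
and so does $N_\bullet$. By induction on $c \geq 0$, $N_\bullet$ is
acyclic.
\endproof

\section{Spans.}\label{span.sec}

\subsection{Definitions.}\label{def.subs}
For a space $X$, let $\Sym X=\coprod_{n \geq 0}(X^n)_{h\Sigma_n}$ be
the free $E_\infty$-monoid on $X$. Its group completion, considered
as a connective spectrum, is $\Sigma^\infty_+X$. For a family of
spaces $X$ over $Y$, put
$$
\N(Y,X)=\Gamma(Y,\Sym X).
$$
This is an $E_\infty$-monoid. Its points are pairs of a finite
covering $Y' \to Y$ and a section of $X$ over $Y'$, and addition is
disjoint union. For a constant family, it is the space of spans from
$Y$ to $X$. We denote its group completion by $\A(Y,X)$, and the
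$p$-completion of $\A(Y,X)$ by $\B(Y,X)$.

The map $\Sym X \to \Omega^\infty\Sph[X]$ induces a map of monoids
$\N(Y,X) \to \Omega^\infty\Gamma(Y,\Sph[X])$. By adjunction, we
obtain the {\em Segal map}
\begin{equation}\label{sigma}
\sigma:\B(Y,X) \to \Gamma(Y,\Sph[X]).
\end{equation}
It is functorial in $X$, and compatible with pullback along any map
$Y_1 \to Y$.

Assume that $Y$ is connected, and let $\T(Y,X) \subset \N(Y,X)$ be
the union of the components where $Y'$ is connected. The groupoid of
finite coverings of $Y$ is the free $E_\infty$-monoid on the
groupoid of connected ones, and $\Gamma(-,X)$ turns disjoint unions
into products. Therefore
\begin{equation}\label{free}
\N(Y,X) \cong \Sym\T(Y,X), \qquad \B(Y,X) \cong \Sph[\T(Y,X)].
\end{equation}
Explicitly, we have
\begin{equation}\label{tomdieck}
\T(Y,X)=\coprod_{(H)}\Gamma(Y_H,X)_{hW_H},
\end{equation}
where $H$ runs over the conjugacy classes of subgroups of finite
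index in $\pi_1Y$. If $Y$ is of finite type, $\pi_1Y$ is a finite
$p$-group and $X$ is $p$-finite, then $\T(Y,X)$ is $p$-finite.

\begin{defn}
A space $Y$ has the {\em Segal property} if it is connected and of
finite type, $\pi_1Y$ is a finite $p$-group, and \eqref{sigma} is an
equivalence for every $p$-finite family $X$ over $Y$.
\end{defn}

\subsection{Fibrations.}
The reason for allowing all $p$-finite families in this definition
is the following.

\begin{lemma}\label{fib}
Let $Y \to \ol{Y}$ be a map to a connected space whose fibers $Y_b$
have the Segal property, and let $X$ be a $p$-finite family over
$Y$. Then the Segal map for $X$ is equivalent to the Segal map for
the $p$-finite family $X'_b=\T(Y_b,X)$ over $\ol{Y}$. In particular,
if $\ol{Y}$ has the Segal property, then so does $Y$.
\end{lemma}

\proof{} Sections over $Y$ can be computed first along the fibers
and then over $\ol{Y}$. By \eqref{free}, this gives
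$$
\N(Y,X)=\Gamma(\ol{Y},\N(Y_b,X))=\Gamma(\ol{Y},\Sym X')
=\N(\ol{Y},X').
$$
Under this identification, the Segal map for $X$ is the composition
$$
\B(\ol{Y},X') \to \Gamma(\ol{Y},\Sph[X'])=\Gamma(\ol{Y},\B(Y_b,X))
\to \Gamma(\ol{Y},\Gamma(Y_b,\Sph[X])).
$$
The first arrow is the Segal map for $X'$. The second is induced by
the Segal maps of the fibers, so it is an equivalence.
\endproof

\subsection{Filtration by degree.}
The decomposition \eqref{tomdieck} is not preserved by pullbacks,
since a connected covering may become disconnected. What survives is
a filtration. For connected $Y$, let $F_n\A(Y,X)$ be the group
completion of the submonoid of $\N(Y,X)$ where all the components of
the covering have degree at most $n$. This is preserved by pullback
along maps of connected spaces. By \eqref{free}, $F_n\A(Y,X)$ is a
direct summand of $\A(Y,X)$, these summands exhaust $\A(Y,X)$, and
$F_1\A(Y,X)=\Sigma^\infty_+\Gamma(Y,X)$.

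\begin{lemma}\label{layers}
For $n \geq 2$, the homology $H_*(F_n\A(Y,X)/F_{n-1}\A(Y,X))$ is
graded by the set $[Y,B\Sigma_n]$ of isomorphism classes of
coverings of degree $n$. The grading is compatible with pullback
along maps of connected spaces, and the piece corresponding to the
trivial covering is zero.
\end{lemma}

\proof{} Let $\N_n \subset \N(Y,X)$ be the part where the covering
has degree $n$, and let $\N_n' \subset \N_n$ be the part where it is
disconnected. Both are preserved by pullback. The natural map
$\Sigma^\infty_+\N_n \to F_n\A$ sends $\Sigma^\infty_+\N'_n$ into
$F_{n-1}\A$. It therefore induces a natural map
$$
H_*(\N_n)/H_*(\N'_n) \to H_*(F_n\A/F_{n-1}\A),
$$
and this is an isomorphism by \eqref{free}. The left-hand side is
graded by means of the projection $\N_n \to \Map(Y,B\Sigma_n)$, and
the trivial covering of degree $n \geq 2$ is disconnected.
\endproof

\section{The comparison theorem.}\label{main.sec}

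\begin{theorem}\label{main}
Let $Y$ be a connected space with finitely many non-trivial homotopy
groups, all finitely generated. Assume that $\pi_1Y$ is a finite
$p$-group and that $\pi_2Y$ is finite. Then for every $p$-finite
family $X$ over $Y$, the Segal map is an equivalence
$$
\bigoplus_{(H)}\Sph\bigl[\Gamma(Y_H,X)_{hW_H}\bigr] \cong
\Gamma(Y,\Sph[X]).
$$
\end{theorem}

By Lemma~\ref{fib}, the theorem is a statement about Eilenberg--Mac
Lane spaces. For $K(\Z/p,1)$, we resolve the coefficients $X$ by
coinduced spaces. For $K(\Z/p,n)$ with $n \geq 2$, we resolve the
base $Y$ by products of copies of $K(\Z/p,n-1)$. When $n=2$, the
terms of this resolution have many coverings, and the main point is
that their contributions cancel.

\subsection{The group of order $p$.}
Let $G=\Z/p$. We use the following form of the theorem of Lin and
Gunawardena. For a spectrum $E$ that is bounded below, the Tate
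diagonal $E \to (E^{\wedge p})^{tG}$ exhibits its target as the
$p$-completion of $E$ (\cite[Theorem III.1.7]{ns}; for $E$ of finite
type, \cite{lr}). For $E=\Sigma^\infty_+Z$, the Tate diagonal is the
composition
$$
\Sigma^\infty_+Z=\Sigma^\infty_+(Z^p)^{hG} \to
(\Sigma^\infty_+Z^p)^{hG} \to (\Sigma^\infty_+Z^p)^{tG},
$$
where $G$ permutes the factors of $Z^p$ cyclically
\cite[Lemma IV.3.1]{ns}.

\begin{prop}\label{cyclic}
The space $BG=K(\Z/p,1)$ has the Segal property.
\end{prop}

\proof{} For a $G$-space $X$, the Segal map takes the form
\begin{equation}\label{two}
\Sph[X^{hG}] \oplus \Sph[X_{hG}] \to \Sph[X]^{hG}.
\end{equation}
Its second component is the completion of a natural map
$\nu:\Sigma^\infty_+X_{hG} \to (\Sigma^\infty_+X)^{hG}$, and we
first identify $\nu$. Its source commutes with colimits in $X$, so
$\nu$ is determined by its restriction to the free orbit $X=G$. In
that case it is the diagonal map from the sphere spectrum to the
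homotopy fixed points of the sum of its copies indexed by $G$, which
is an equivalence. The norm map has the same source and target, and
is also an equivalence for $X=G$. Hence $\nu$ differs from the norm
map by an automorphism of the source.

It follows that \eqref{two} is an equivalence if and only if
$\Sigma^\infty_+X^{hG} \to (\Sigma^\infty_+X)^{tG}$ is an
equivalence after $p$-completion. By the theorem quoted above, this
is so when $X=Z^p$ is coinduced from a space $Z$.

Now let $X$ be any $p$-finite $G$-space, and consider the
cosimplicial $G$-space $X^m=\Map(G^{m+1},X)$, where $G$ acts
diagonally on $G^{m+1}$ and by conjugation on maps. Since $G^{m+1}$
is a free $G$-set, each $X^m$ is coinduced, and we have
$X \cong \Map(EG,X)=\Tot X^\bullet$. Hence
$X^{hG} \cong \Tot(X^\bullet)^{hG}$. We also have
$X_{hG} \cong \Tot(X^\bullet_{hG})$, because both sides fiber over
$BG$ with fiber $X$. Lemma~\ref{tot} applies to each of $X^\bullet$,
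$(X^\bullet)^{hG}$ and $X^\bullet_{hG}$. It shows that the map
\eqref{two} for $X$ is the totalization of the maps \eqref{two} for
the spaces $X^m$, and these are equivalences.
\endproof

\subsection{Descent.}

\begin{prop}\label{descent}
Let $Y_\bullet$ be a simplicial space such that $Y_0$ is a point and
every $Y_m$ has the Segal property. Assume that its realization $Y$
is simply connected and of finite type. Then $Y$ has the Segal
property.
\end{prop}

\proof{} Let $X$ be a $p$-finite family over $Y$. Since $Y$ is
simply connected, $\B(Y,X)=\Sph[\Gamma(Y,X)]$. The functor
$\Gamma(-,X)$ turns colimits into limits, so the Segal map for $Y$
is the composition
$$
\Sph[\Gamma(Y,X)] \to \Tot\Sph[\Gamma(Y_\bullet,X)] \to
\Tot\B(Y_\bullet,X) \to \Tot\Gamma(Y_\bullet,\Sph[X]).
$$
The first arrow is an equivalence by Lemma~\ref{tot}, and the third
by assumption. The cofiber of the second is $\Tot\wh{Q}^\bullet$,
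where
$$
Q^\bullet=\A(Y_\bullet,X)/F_1\A(Y_\bullet,X).
$$
Fix an integer $t$. The cosimplicial vector space $H_t(Q^\bullet)$
has an exhaustive increasing filtration with quotients
$$
H_t\bigl(F_n\A(Y_\bullet,X)/F_{n-1}\A(Y_\bullet,X)\bigr), \qquad
n \geq 2.
$$
By Lemma~\ref{layers}, such a quotient is graded by the cosimplicial
finite set $K^\bullet=[Y_\bullet,B\Sigma_n]$. This set is pointed by
the trivial covering, the corresponding graded piece vanishes, and
$K^0$ is a point. Thus the quotient is acyclic by
Lemma~\ref{boole}. A filtered union of acyclic complexes is acyclic,
so $H_t(Q^\bullet)$ is acyclic for every $t$.

The spectral sequence of the cosimplicial spectrum
$H\Fp \wedge Q^\bullet$ therefore has $E_2=0$. Its tower of partial
totalizations then has pro-trivial homotopy groups, and
$\Tot(H\Fp \wedge Q^\bullet)=0$. By Lemma~\ref{crit}, applied with
$E=0$, we get $\Tot\wh{Q}^\bullet=0$.
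\endproof

\proof[Proof of Theorem~\ref{main}.] We have to show that $Y$ has
the Segal property. By Proposition~\ref{cyclic}, this holds for
$K(\Z/p,1)$. Let $n \geq 2$, and assume that it holds for
$K(\Z/p,n-1)$. Then it holds for all the powers $K(\Z/p,n-1)^m$ by
Lemma~\ref{fib}. These are the terms of the bar construction for
$K(\Z/p,n)$, so $K(\Z/p,n)$ has the Segal property by
Proposition~\ref{descent}. By Lemma~\ref{fib} again, every connected
$p$-finite space has the Segal property.

Next, let $Y=K(\Z/q,n)$ with $n \geq 2$ and $q \neq p$ a prime. Then
Lemma~\ref{acyclic} applies to the inclusion of a point into $Y$,
and the Segal map is the identity map of $\Sph[X_y]$.

Finally, let $Y=K(\Z,n)$ with $n \geq 3$, and put
$Y_k=K(\Z/p^k,n-1)$. The Bockstein map $\colim Y_k \to Y$ has fiber
$K(\Z[1/p],n-1)$, so Lemma~\ref{acyclic} applies to it. Thus the
$p$-finite space $\Gamma(Y,X)$ is the limit of the spaces
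$\Gamma(Y_k,X)$. The $Y_k$ are simply connected and $p$-finite, and
by Lemma~\ref{tower}~(iii) and (i),
$$
\Sph[\Gamma(Y,X)] \cong \lim\Sph[\Gamma(Y_k,X)] \cong
\lim\Gamma(Y_k,\Sph[X]) \cong \Gamma(Y,\Sph[X]).
$$

A general $Y$ as in the theorem fibers over the $p$-finite space
$B\pi_1Y$, and its universal covering is an iterated extension of
the simply connected Eilenberg--Mac Lane spaces just
considered. Apply Lemma~\ref{fib}.
\endproof

\subsection{Infinite second homotopy group.}
The assumption on $\pi_2Y$ cannot be dropped, since the circle
transfer gives additional stable cohomotopy classes of $K(\Z,2)$,
see \cite{rav}. However, such classes only appear in positive
degrees.

\begin{prop}\label{pi0}
Let $Y$ be a simply connected space with finitely many non-trivial
homotopy groups, all finitely generated, and let $X$ be a $p$-finite
family over $Y$. Then $\Gamma(Y,\Sph[X])$ is connective, and the
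Segal map induces an isomorphism
$\Z_p\br{\pi_0\Gamma(Y,X)} \cong \pi_0\Gamma(Y,\Sph[X])$.
\end{prop}

\proof{} Let $T$ be the torus for which $\pi_2BT$ is the quotient of
$\pi_2Y$ by its torsion. The fiber of $Y \to BT$ satisfies the
assumptions of Theorem~\ref{main}, so by Lemma~\ref{fib} we may
assume that $Y=BT$. Let $T_k \subset T$ be the subgroup of elements
killed by $p^k$. Lemma~\ref{acyclic} applies to
$\colim BT_k \to BT$, and together with Theorem~\ref{main}, it gives
$$
\Gamma(BT,\Sph[X]) \cong \lim\B(BT_k,X).
$$
The spectra on the right are connective, and their homotopy groups
are finitely generated $\Z_p$-modules, so there are no $\lim^1$
terms.

For a subgroup $H \subset T_k$, the action of $T_k/H$ on $X^{hH}$
extends to the connected group $T/H$, so it is trivial on
$\pi_0$. Hence $\pi_0\B(BT_k,X)$ is free on the pairs $(H,z)$, with
$H \subset T_k$ and $z \in \pi_0X^{hH}$. For the same reason, the
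restriction of such a pair to $T_{k-1}$ is $[T_k:HT_{k-1}]$ times a
single pair. If $H \neq T_k$, this index is divisible by $p$,
because $T_{k-1}=pT_k$.

The pairs with $H=T_k$ therefore span a subtower, and in the
quotient tower all transition maps are divisible by $p$, so that its
limit is zero. We conclude that $\pi_0\Gamma(BT,\Sph[X])$ is the
limit of the modules $\Z_p\br{\pi_0X^{hT_k}}$. As in
Lemma~\ref{tower}~(iii), the tower $\pi_0X^{hT_k}$ is pro-isomorphic
to the finite set $\pi_0X^{hT}$, and we are done.
\endproof

\section{Stable maps and Tate cohomology.}\label{stable.sec}

\subsection{The category of spans.}
For a constant family, $\N(Y,X)$ is the space of maps of
$E_\infty$-monoids $\Sym Y \to \Sym X$. Composition of such maps is
the usual composition of spans by fibered products, and the Segal
map comes from the functor that sends a monoid to the $p$-completion
of its group completion. Both sides of \eqref{sigma} turn finite
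disjoint unions in $Y$ into direct sums. Thus Theorem~\ref{main} has
the following immediate consequence.

\begin{corr}\label{spans}
For any $p$-finite spaces $Y$ and $X$, the function spectrum
$F(\Sph[Y],\Sph[X])$ is the $p$-completed group completion of the
space of spans from $Y$ to $X$, compatibly with composition. Its
$\pi_0$ is the free $\Z_p$-module on the isomorphism classes of
spans $Y \gets Y' \to X$ with connected $Y'$. If $Y$ is simply
connected, then $F(\Sph[Y],\Sph[X]) \cong \Sph[\Map(Y,X)]$.\endproof
\end{corr}

\begin{exa}
Let $A$ be a finite abelian $p$-group, and let $n \geq 2$. Then the
endomorphism ring of $\Sph[K(A,n)]$ in the homotopy category is the
monoid ring $\Z_p\br{\End(A)}$ of the multiplicative monoid
$\End(A)$. For $A=\Z/p$, this ring is the product of $p$ copies of
$\Z_p$. Hence $\Sigma^\infty K(\Z/p,n)$ is a sum of exactly $p-1$
indecomposable spectra, with no non-zero maps of degree $0$ between
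distinct summands.
\end{exa}

\subsection{The gluing functor.}
Let $Y$ be a connected $p$-finite space, and let $O_Y$ be the
category of its connected finite coverings of degree greater than
$1$. We treat an object $T \in O_Y$ as a family of finite sets over
$Y$.

\begin{defn}
For a family $E$ of $p$-complete spectra over $Y$, the spectrum
$\Phi^YE$ is the $p$-completed cofiber of the map
$$
\colim_{T \in O_Y}\Gamma(Y,T_+ \wedge E) \to \Gamma(Y,E).
$$
\end{defn}

For $Y=BG$, this is the quotient of $E^{hG}$ by the transfers from
proper subgroups, that is, the spectral version of Kaledin's
generalized Tate cohomology \cite[Section 7]{ka}. For a constant
family, $\Phi^YE$ is a functor of the spectrum $E$, and it carries a
natural action of the group of self-equivalences of $Y$.

\begin{prop}\label{tate}
Let $Y$ be a connected $p$-finite space.
\begin{enumerate}
\item For any $p$-finite family $X$ over $Y$, the natural map
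  $\Sph[\Gamma(Y,X)] \to \Phi^Y\Sph[X]$ is an equivalence.
\item For any space $X$ with an approximation $\{X_i\}$, we have
$$
F(\Sph[Y],\Sph[X]) \cong \lim\B(Y,X_i), \qquad
\Phi^Y\Sph[X] \cong \lim\Sph[\Map(Y,X_i)].
$$
\end{enumerate}
\end{prop}

\proof{} By Theorem~\ref{main}, we have
$\Gamma(Y,T_+ \wedge \Sph[X]) \cong \Sph[\T(Y,T \times X)]$,
functorially in $T$. The fiber of $\T(Y,T \times X) \to \T(Y,X)$
over a point with covering $Y'$ is the set $\Map_Y(Y',T)$. If $Y'$
has degree greater than $1$, this is a corepresentable functor of
$T \in O_Y$, so its colimit is contractible. If $Y'$ has degree $1$,
the set is empty. Thus the colimit of the spaces $\T(Y,T \times X)$
is the complement of $\Gamma(Y,X)$ in $\T(Y,X)$. This proves (i).

For (ii), we have $\Sph[X] \cong \lim\Sph[X_i]$ by
Lemma~\ref{tower}, and the first formula follows from
Theorem~\ref{main}. The same theorem shows that the spectra
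$\Gamma(Y,T_+ \wedge \Sph[X_i])$ are connective. Since $O_Y$ is
equivalent to a category with finitely many morphisms, the colimit
over $O_Y$ commutes with the limit over $i$, and the second formula
follows from (i).
\endproof

In particular, the tower of unstable mapping spaces $\Map(BG,X_i)$
has limit homology that is a functor of the spectrum $\Sph[X]$, for
every finite $p$-group $G$. This is what we will use in
Section~\ref{fusion.sec}.

\subsection{Rigidity.}

\begin{theorem}\label{rigid}
Let $X$ and $X'$ be spaces such that $\Sph[X] \cong \Sph[X']$.
\begin{enumerate}
\item If both are connected and $p$-finite, then $X \cong X'$.
\item If both are simply connected, with finitely many non-trivial
  homotopy groups, all finitely generated, then
  $\wh{X} \cong \wh{X}'$.
\end{enumerate}
\end{theorem}

\proof{} Let $f:\Sph[X] \to \Sph[X']$ and $g:\Sph[X'] \to \Sph[X]$
be mutually inverse maps.

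In case (i), expand $f$ and $g$ as in Corollary~\ref{spans}. The
identity span of $X$ must occur as a component of the composition of
a span $X \gets \wt{X} \to X'$ that occurs in $f$ and a span
$X' \gets \wt{X}' \to X$ that occurs in $g$. This says that the
identity of $X$ factors through the connected covering $\wt{X}'$ of
$X'$. Hence $|\pi_jX| \leq |\pi_j\wt{X}'| \leq |\pi_jX'|$ for all
$j \geq 1$. By symmetry these are equalities. Therefore $\wt{X}'=X'$
and the retraction $X' \to X$ is an equivalence.

In case (ii), choose approximations $r_i:X \to X_i$ and
$r'_j:X' \to X'_j$ by connected spaces, with limits $\wh{X}$ and
$\wh{X}'$. Fix a large integer $N$, and choose $i$ so that $r_i^*$
is surjective on cohomology in degrees $\leq N$. By
Proposition~\ref{pi0}, $r_i \circ g$ is a finite linear combination
of ordinary maps $X' \to X_i$. By Lemma~\ref{tower}~(ii), these maps
all factor through some $X'_j$. Likewise, the maps $r'_m \circ f$
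form a compatible system of elements $f_m \in \Z_p\br{[X,X'_m]}$.

Now $r_i=r_i \circ g \circ f$ is a basis element of
$\Z_p\br{[X,X_i]}$. Hence $r_i \simeq v \circ u_j$ for some map
$v:X'_j \to X_i$ and some map $u_j:X \to X'_j$ that occurs in $f_j$.
Any map that occurs in $f_m$ lifts to a map that occurs in
$f_{m+1}$, so $u_j$ lifts to a map $u:X \to \wh{X}'$. By
construction, $u^*$ is surjective on cohomology in degrees
$\leq N$. The cohomology groups of $X$ and $X'$ have the same finite
dimensions, so $u^*$ is bijective in these degrees. Then
$\wh{u}:\wh{X} \to \wh{X}'$ is an isomorphism on $\pi_k$ for $k<N$,
and if $N$ is large enough, it is an equivalence.
\endproof

\section{Relation to fusion systems.}\label{fusion.sec}

\subsection{Recollection.}
We follow \cite{ako} and \cite{blo}. A {\em fusion system} $\F$ over
a finite $p$-group $S$ is a category whose objects are the subgroups
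of $S$ and whose morphisms are injective homomorphisms. It must
contain the homomorphisms induced by conjugation in $S$, and each of
its morphisms must be an $\F$-isomorphism followed by an
inclusion. We write $\Aut_S(Q)$ for the group of automorphisms of
$Q$ induced by $N_S(Q)$.

A subgroup $Q$ is {\em fully automized} if $\Aut_S(Q)$ has index
prime to $p$ in $\Aut_\F(Q)$. It is {\em receptive} if every
$\F$-isomorphism $\phi:P \to Q$ extends to an $\F$-morphism
$N_\phi \to S$. Here $N_\phi$ is the group of those $g \in N_S(P)$
whose conjugation action on $P$ is carried by $\phi$ into
$\Aut_S(Q)$. The system $\F$ is {\em saturated} if every subgroup is
$\F$-isomorphic to one that is fully automized and receptive.

A subgroup $P$ is {\em centric} if $C_S(Q)=Z(Q)$ for all $Q$ that
are $\F$-isomorphic to $P$. The category $\Oo(\F^c)$ has the centric
subgroups as objects, and its morphisms $P \to Q$ are
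$\F$-morphisms up to conjugation in $Q$. A {\em $p$-local finite
group} is a saturated fusion system together with a centric linking
system $\Lk$, and its classifying space is the $p$-completion of the
nerve $|\Lk|$. All that we need to know about linking systems is
contained in two results of Broto, Levi and Oliver. In both, $\F$ is
saturated.
\begin{enumerate}
\item If a functor $\wt{B}$ from $\Oo(\F^c)$ to spaces lifts the
  functor $P \mapsto BP$ with values in the homotopy category, then
  there is a centric linking system $\Lk$ for $\F$ such that
  $|\Lk| \cong \colim\wt{B}$, compatibly with the maps from $BS$
  (\cite[Section 2]{blo}, \cite[III.5]{ako}).
\item Restriction to $BS$ identifies $H^*(|\Lk|)$ with the ring of
  {\em stable elements}, that is, of classes $u \in H^*(BS)$ such
  that $\phi^*u=u|_P$ for all $P \subset S$ and
  $\phi \in \Hom_\F(P,S)$ (\cite[Theorem 5.8]{blo}).
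\end{enumerate}

\begin{defn}
A {\em retractive transfer triple} over $S$ consists of a connected
nilpotent $p$-complete space $X$ with finite fundamental group, a
map $f:BS \to X$ that makes $H^*(BS)$ a finitely generated
$H^*(X)$-module, and a map $t:\Sph[X] \to \Sph[BS]$ such that
$f \circ t \simeq \id$ and
\begin{equation}\label{frob}
(\id \wedge t) \circ \Delta_X \simeq
(f \wedge \id) \circ \Delta_{BS} \circ t
\end{equation}
as maps $\Sph[X] \to \Sph[X \times BS]$, where $\Delta$ stands for
the diagonal.
\end{defn}

The classifying space of any $p$-local finite group carries such a
structure \cite{r1}, \cite{r2}. Miller's conjecture is the converse.

\begin{theorem}\label{miller}
Let $\br{X,f,t}$ be a retractive transfer triple over $S$. For
subgroups $P,Q \subset S$, let $\Hom_\F(P,Q)$ be the set of
homomorphisms $\phi:P \to Q$ such that
$f|_{BQ} \circ B\phi \simeq f|_{BP}$. Then $\F$ is a saturated
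fusion system, and it has a centric linking system $\Lk$ such that
$X$ is equivalent to the $p$-completion of $|\Lk|$, compatibly with
the maps from $BS$.
\end{theorem}

We fix the triple for the rest of the paper, and start with two
observations.

First, the morphisms of $\F$ are injective. Indeed, if one of them
killed a subgroup $C$ of order $p$, then $f|_{BC}$ would be
null-homotopic. But $H^*(BC)$ is finitely generated over $H^*(BS)$
by the Evens--Venkov theorem, hence over $H^*(X)$, and it is
infinite-dimensional. The other axioms of a fusion system are clear.

Second, the reduced cohomology of $X$ with coefficients in $\Z_p$ is
a retract of that of $BS$, so it is finite in each degree. Since $X$
is nilpotent and $p$-complete, its homotopy groups are then finite
$p$-groups. Its Postnikov tower $\{X_i\}$ is therefore an
approximation, and $[BP,X]=\lim[BP,X_i]$ for any finite $p$-group
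$P$.

\subsection{Coefficients of the transfer.}
Let $P$ be a finite $p$-group, and let $\Rep(P,S)=[BP,BS]$ be the
set of homomorphisms $P \to S$ up to conjugation in $S$. For
$\psi \in \Rep(P,S)$, we abbreviate $f \circ B\psi$ to $f\psi$. By
Corollary~\ref{spans}, the stable maps from $BP$ to $BS$ have a
basis formed by the conjugacy classes of pairs $(R,\theta)$ of a
subgroup $R \subset P$ and a homomorphism $\theta:R \to S$. For
$x \in [BP,X]$, let
$$
c(x,\psi) \in \Z_p
$$
be the coefficient of $(P,\psi)$ in $t \circ x$. These numbers are
invariant under isomorphisms of the group $P$.

\begin{lemma}\label{coeff}
We have $c(x,\psi)=0$ unless $f\psi=x$, and $\sum_\psi c(x,\psi)=1$.
In particular, every $x \in [BP,X]$ is of the form $f\psi$, and
$[BP,X]$ is finite.
\end{lemma}

\proof{} Choose $i$ so large that the finite subset of $[BP,X]$
formed by $x$ and all the $f\psi$ injects into $[BP,X_i]$. Compose
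\eqref{frob} with $x$ and with the projection to the $p$-finite
space $X_i \times BS$. The left-hand side becomes
$(x \wedge (t \circ x)) \circ \Delta_{BP}$. A term $(R,\theta)$ of
$t \circ x$ thus contributes the span given by
$(x|_{BR},B\theta):BR \to X_i \times BS$ to the left-hand side, and
the span given by $(f\theta,B\theta)$ to the right-hand side. By
Corollary~\ref{spans}, we may compare the terms with $R=P$, and we
obtain
$$
\sum_\psi c(x,\psi)\,(x,\psi)=\sum_\psi c(x,\psi)\,(f\psi,\psi)
$$
in $\Z_p\br{[BP,X_i] \times \Rep(P,S)}$. This proves the first
claim. In the same way, $f \circ t \circ x=x$ gives
$\sum_\psi c(x,\psi)\,f\psi=x$, which proves the second.
\endproof

Now put $\omega=t \circ f$, and write $\omega=\sum_b a_b\,b$, where
$a_b \in \Z_p$ and $b=(R,\theta)$ runs over the basis of stable
self-maps of $BS$. For homomorphisms $\phi,\psi:P \to S$, let
$T_b(\phi,\psi)$ be the set of cosets $sR \in S/R$ such that
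$s^{-1}\phi(P)s \subset R$ and the homomorphism
$u \mapsto \theta(s^{-1}\phi(u)s)$ is $S$-conjugate to $\psi$. The
components of degree $1$ in the pullback of the covering
$BR \to BS$ along $B\phi$ correspond to the cosets fixed by
$\phi(P)$. Therefore
\begin{equation}\label{marks}
c(f\phi,\psi)=\sum_b a_b\,|T_b(\phi,\psi)|.
\end{equation}
We denote the inclusion of a subgroup $P \subset S$ by $\iota_P$.

\begin{lemma}\label{generated}
If $b=(R,\theta)$ and $a_b \neq 0$, then $\theta \in \Hom_\F(R,S)$.
\end{lemma}

\proof{} Assume the contrary, and take a counterexample
$b=(R,\theta)$ with $|R|$ maximal. Then $f\theta \neq f\iota_R$, so
$c(f\iota_R,\theta)=0$ by Lemma~\ref{coeff}. Let $b'=(R',\theta')$
give a non-zero term in \eqref{marks} for $\phi=\iota_R$,
$\psi=\theta$. Then up to conjugation, $(R,\theta)$ is a restriction
of $(R',\theta')$. If $|R'|>|R|$, then $\theta'$ lies in $\F$ by
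maximality, hence so does $\theta$, which is not the case. Thus
$b'=b$, and $a_b\,|T_b(\iota_R,\theta)|=0$. But this set contains
the trivial coset, so $a_b=0$, a contradiction.
\endproof

\subsection{Saturation.}
The following counting argument is a version of those used by Puig
\cite{pu} and by Ragnarsson and Stancu \cite{rs} for characteristic
bisets and idempotents.

\begin{prop}\label{sat}
The fusion system $\F$ is saturated.
\end{prop}

\proof{} Fix $P \subset S$, and let $x=f\iota_P$. The classes
$\psi \in \Rep(P,S)$ with $f\psi=x$ are the classes of
$\F$-morphisms $P \to S$. The group $\Aut_\F(P)$ acts on them by
precomposition, and $c(x,\psi)$ is constant on the orbits. The orbit
of $\psi$ has $[\Aut_\F(Q):\Aut_S(Q)]$ elements, where
$Q=\psi(P)$. Since $\sum_\psi c(x,\psi)=1$, there is a $\psi$ whose
orbit has cardinality prime to $p$ and for which $c(x,\psi)$ is a
unit. For this $\psi$, the subgroup $Q$ is fully automized, and
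$c(f\iota_Q,\iota_Q)=c(x,\psi)$ is a unit.

We claim that $Q$ is receptive. Let $\phi:P' \to Q$ be an
$\F$-isomorphism, and consider it as a map to $S$. Then
$c(f\iota_{P'},\phi)=c(f\iota_Q,\iota_Q)$ is a unit. By
\eqref{marks}, there is a pair $b=(R,\theta)$ with $a_b \neq 0$ such
that the cardinality of $T=T_b(\iota_{P'},\phi)$ is prime to $p$.

The group $N_\phi$ acts on $T$ by left translation. Indeed, if
$sR \in T$ and $g \in N_\phi$, then the homomorphism attached to
$gsR$ is $S$-conjugate to $u \mapsto \phi(g^{-1}ug)$, and this is
$S$-conjugate to $\phi$ by the definition of $N_\phi$. Since
$N_\phi$ is a $p$-group, it fixes some $sR \in T$. Then
$s^{-1}N_\phi s \subset R$, and $g \mapsto \theta(s^{-1}gs)$ is an
$\F$-morphism $N_\phi \to S$ by Lemma~\ref{generated}. Its
restriction to $P'$ is $S$-conjugate to $\phi$, so a conjugate of it
extends $\phi$.
\endproof

\subsection{Centric subgroups.}
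So far we have only used stable maps of degree $0$. The next step
needs the whole spectrum $\Phi^{BP}\Sph[X]$. For a finite $p$-group
$P$ with center $Z$, the group $BZ$ acts on $BP$, and hence on
$\Map(BP,X)$ and on $\Phi^{BP}E$ for any $p$-complete spectrum
$E$. We denote the component of a mapping space that contains $x$ by
the subscript $x$.

\begin{prop}\label{centric}
Let $P \subset S$ be centric, and let $x=f\iota_P$. Then the orbit
map $BZ \to \Map(BP,X)_x$ is an equivalence.
\end{prop}

\proof{} By Proposition~\ref{tate}, we have isomorphisms
$$
H_*(\Phi^{BP}\Sph[BS]) \cong
\bigoplus_{\psi \in \Rep(P,S)}H_*(\Map(BP,BS)_\psi),
$$
$$
H_*(\Phi^{BP}\Sph[X]) \cong \lim_i H_*(\Map(BP,X_i))
$$
of modules over the connected graded algebra $\Lambda=H_*(BZ)$. The
set $[BP,X]$ is finite, so the tower $[BP,X_i]$ is pro-isomorphic to
it. The second module is therefore the direct sum of the modules
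$$
M_y=\lim_i H_*(\Map(BP,X_i)_y), \qquad y \in [BP,X].
$$
The maps $f$ and $t$ induce $\Lambda$-linear maps with
$f_*t_*=\id$, and $f_*$ sends the summand $\psi$ into $M_{f\psi}$.
Hence $M_x$ is a retract of the sum of the modules
$H_*(\Map(BP,BS)_\psi)$ over those $\psi$ for which $f\psi=x$.

Such a $\psi$ is an $\F$-morphism, and $P$ is centric. Therefore the
orbit map $BZ \to \Map(BP,BS)_\psi=BC_S(\psi(P))$ is an
equivalence. Thus $M_x$ is a retract of a free $\Lambda$-module
generated in degree $0$, and since $\Lambda$ is connected, $M_x$ is
itself free on generators of degree $0$. Its component of degree $0$
is $\Fp$. Hence the orbit map induces an isomorphism
$\Lambda \cong M_x$.

This means that the tower of connected $p$-finite spaces
$\Map(BP,X_i)_x$ is an approximation of $BZ$. By
Lemma~\ref{tower}~(ii), its limit is $BZ$. On the other hand, the
fundamental groups in the tower are finite, so the limit is
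connected and coincides with $\Map(BP,X)_x$.
\endproof

\proof[Proof of Theorem~\ref{miller}.] By Proposition~\ref{sat},
$\F$ is saturated. Let $\Oo$ be the full subcategory of the
$\infty$-category of spaces over $X$ spanned by the maps
$f\iota_P:BP \to X$ with $P$ centric. The space of maps from $P$ to
$Q$ in $\Oo$ is the fiber of
$$
\Map(BP,BQ) \to \Map(BP,X)
$$
over $x=f\iota_P$. The components of the source that map to the
component of $x$ are indexed by the morphisms $\phi:P \to Q$ in
$\Oo(\F^c)$. Each of them is $BC_Q(\phi(P)) \cong BZ(P)$, and by
Proposition~\ref{centric} it maps to $\Map(BP,X)_x$ by an
equivalence. Hence $\Oo$ is equivalent to the ordinary category
$\Oo(\F^c)$.

Forgetting the map to $X$, we obtain a functor $\wt{B}$ from
$\Oo(\F^c)$ to spaces that lifts $P \mapsto BP$, together with a map
$\colim\wt{B} \to X$ that extends $f$. By the first of the two
results of Broto, Levi and Oliver, $\colim\wt{B} \cong |\Lk|$ for a
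centric linking system $\Lk$. It remains to show that $|\Lk| \to X$
is an isomorphism on mod $p$ cohomology. By the second result, this
amounts to showing that $f^*$ identifies $H^*(X)$ with the ring of
stable elements.

The map $f^*$ is injective because $t^*f^*=\id$, and its image
consists of stable elements by the definition of $\F$. Conversely,
let $u$ be a stable element. By Lemma~\ref{generated}, for any
$b=(R,\theta)$ with $a_b \neq 0$ we have
$$
b^*u=\operatorname{tr}_R^S(\theta^*u)=\operatorname{tr}_R^S(u|_R)
=[S:R]\,u.
$$
Thus $\omega^*u=\varepsilon u$, where $\varepsilon=\sum_b a_b[S:R]$
does not depend on $u$. Since $\omega^*$ is the identity on
$H^0(BS)$, we have $\varepsilon \equiv 1 \bmod p$. Therefore
$u=\omega^*u=f^*(t^*u)$ lies in the image of $f^*$.
\endproof

\end{document}
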